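\documentclass[11pt,reqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\newcommand{\dv}{\mathbf{d}}
\newcommand{\sv}{\mathbf{s}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\W}{\mathfrak{W}}

\title{Asymptotic enumeration of hypergraphs of every uniformity by degree sequence, and the degree sequence of a random hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
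We find the asymptotic number of $d$-regular $k$-uniform hypergraphs on $n$ vertices for every $d$ and every $3\le k\le n-3$. This is a special case of one formula for nearly regular degree sequences that holds at all densities and uniformities. It follows that the degrees of a random $k$-uniform hypergraph behave like independent hypergeometric variables conditioned on their sum. This proves a conjecture of Kam\v{c}ev, Liebenau and Wormald for these $k$, under a weaker hypothesis than was conjectured. The proof is elementary, and rests on an exact expression for the ratio between the numbers of hypergraphs with two neighbouring degree sequences.
\end{abstract}

\section{Introduction}\label{s:intro}

This paper concerns the number of $k$-uniform hypergraphs, or \emph{$k$-graphs}, with a given degree sequence. We show that for nearly regular sequences a single asymptotic formula holds, however the size and the number of the edges vary with the number of vertices. This gives a simple model for the degree sequence of a random $k$-graph.

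For graphs, the corresponding questions have been answered. McKay and Wormald found formulae in the dense and the sparse range~\cite{MWhigh,MWlow}, and showed that such formulae turn the degrees of a random graph into nearly independent binomial variables~\cite{MWdeg}. Liebenau and Wormald~\cite{LW} closed the gap between the two ranges.

For hypergraphs there is the additional parameter $k$, and the known results cover several separate regions. Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS1} counted sparse regular $k$-graphs for fixed $k$. Blinovsky and Greenhill~\cite{BG} treated sequences whose maximum $\Delta$ and sum $M$ satisfy $k^4\Delta^3=o(M)$. Kam\v{c}ev, Liebenau and Wormald~\cite{KLW} extended the method of~\cite{LW} to a wide range of densities when $k<n^C$ with $C<1/9$. When the number of edges is sufficiently large, Fourier methods apply. They were used by Kuperberg, Lovett and Peled~\cite{KLP} for regular hypergraphs and designs, and by Greenhill, Isaev, Makai and McKay~\cite{GIMM} for more general sequences. These results leave gaps when the edges are large and not very numerous.

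To state what we prove in the regular case, we fix some notation. For $k$-graphs with vertex set $[n]=\{1,\ldots,n\}$ and $m$ edges, put
\[
N=\binom nk,\qquad p=\frac kn,\qquad \mu=\frac mN,\qquad d=pm,\qquad \sigma^2=d(1-p)(1-\mu),
\]
so that $d$ is the average degree. Also put $k_*=\min\{k,n-k\}$ and $m_*=\min\{m,N-m\}$.

\begin{thm}\label{t:regular}
Let $3\le k\le n-3$ and $0<d<\binom{n-1}{k-1}$ be integers such that $m=nd/k$ is an integer. As $n\to\infty$, uniformly in $k$ and $d$, the number of $d$-regular $k$-graphs on $[n]$ is asymptotic to
\[
\Big(1-\frac1{m_*}\Big)^{(m_*-1)/2}\sqrt{2\pi n\sigma^2}\;
\binom{\binom{n-1}{k-1}}{d}^{\!n}\binom{\binom{n-1}{k}}{m-d}^{\!n}\binom Nm^{\!1-n}.
\]
\end{thm}

The values $k=1$ and $k=n-1$ are trivial, and $k=2$ and $k=n-2$ amount to the graph case. So the asymptotic number of regular $k$-graphs is now known for all $k$ and $d$.

\subsection{Conjectures and results}

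Let $\cD=\cD_k(n,m)$ be the degree sequence of a uniformly random $k$-graph on $[n]$ with $m$ edges. Each degree has the hypergeometric distribution
\[
h(j)=\binom{pN}{j}\binom{(1-p)N}{m-j}\Big/\binom Nm .
\]
Let $\cT=\cT_k(n,m)$ be a sequence of $n$ independent variables with distribution $h$, conditioned on having sum $km$. We write $\omega$ for a function tending to infinity, not necessarily the same at each occurrence.

\begin{conj}[Kam\v{c}ev, Liebenau and Wormald~\cite{KLW}]\label{conj}
Let $2\le k\le n-2$ and $m_*=\omega\log n$. Then there is a set $\W$ that has probability $1-n^{-\omega}$ in both $\cD$ and $\cT$, such that $\pr_\cD(\dv)\sim\pr_\cT(\dv)$ uniformly for $\dv\in\W$.
\end{conj}

We measure the spread of a sequence $\dv=(d_1,\ldots,d_n)$ with sum $km$ by
\[
\rho=\rho(\dv)=\frac1{n\sigma^2}\sum_{i=1}^n(d_i-d)^2 .
\]
Thus $\rho=0$ for a regular sequence, and $\rho$ is close to $1$ for a typical one. Put $\nu=\min\{n,k_*m_*\}$. Our main result is as follows.

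\begin{thm}\label{t:main}
Let $3\le k\le n-3$ and $m_*\ge2$, and suppose that $k_*m_*\to\infty$. Then
\[
\pr_\cD(\dv)=\pr_\cT(\dv)\Big(\frac{m_*-1}{m_*-\rho}\Big)^{(m_*-1)/2}e^{o(1+\rho)}
\]
uniformly for all integer sequences $\dv$ with sum $km$ that satisfy
\[
\max_i|d_i-d|\le \nu^{1/100}(1+\sigma)\qquad\text{and}\qquad\rho\le 2m_*/3 .
\]
\end{thm}

Multiplying by $\binom Nm$ gives the number of $k$-graphs with degree sequence $\dv$. When $\rho$ is bounded the relative error is $o(1)$. If in addition $m_*\to\infty$, the formula reads
\[
\pr_\cD(\dv)\sim\pr_\cT(\dv)\,e^{(\rho-1)/2}.
\]

\begin{cor}\label{c:model}
Conjecture~\ref{conj} holds for all $3\le k\le n-3$. Its conclusion remains true if the hypothesis $m_*=\omega\log n$ is weakened to $k_*m_*\to\infty$.
\end{cor}

As in~\cite{LW,KLW}, we compare degree sequences that differ by moving one unit of degree, and fix the normalising constant at the end using concentration. We do not solve a system of recursive equations for the ratios. We write each ratio exactly as an expectation, in a form that has the difference between the two degrees as a factor. Because of that factor, fairly crude estimates are enough.

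The main difficulty is with large edges, where two vertices lie in many common edges. There we use the same identity a second time, with the roles of vertices and edges exchanged. A precise estimate about two vertices is thereby reduced to a law of large numbers for the intersection of two edges.

Section~\ref{s:prelim} contains notation and the concentration results for the two models. The ratio identity is in Section~\ref{s:ratios}. Section~\ref{s:sparse} outlines the method and treats the sparse case, which includes the large edges just mentioned. The intermediate and dense cases are in Sections~\ref{s:middle} and~\ref{s:dense}. We complete the proofs in Section~\ref{s:proofs}, and make some final remarks in Section~\ref{s:final}.

\subsection{Further comments}

In the sparse case we count $0$-$1$ matrices with equal column sums. For such matrices, formulae of the same shape were proved under restrictions on the density or the aspect ratio by Canfield and McKay~\cite{CM}, by Canfield, Greenhill and McKay~\cite{CGM}, and by Liebenau and Wormald~\cite{LWbip}. The factor $(1-1/m)^{(m-1)/2}$ already appears in~\cite{CM}.

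The intermediate and dense cases overlap substantially with~\cite{BG,GIMM,KLW}. We include short proofs for them so that the whole range is covered with one set of hypotheses.

Moving an edge from one vertex to another is the degree switching of~\cite{LW}. Redistributing all the movable edges at once is the step of the Curveball algorithm~\cite{Strona}. The switching in Section~\ref{s:middle} is of the kind used in~\cite{DFRS2}.

\section{Preliminaries and notation}\label{s:prelim}

Hypergraphs have no repeated edges, and $g(\dv)$ is the number of $k$-graphs on $[n]$ with degree sequence $\dv$. Asymptotics are for $n\to\infty$, and $c$ and $C$ in exponents and bounds denote positive absolute constants. To prove a uniform estimate it is enough to prove it along an arbitrary sequence of parameters, and we may pass to subsequences. In particular, we may assume that either $k$ is bounded or $k\to\infty$.

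We may replace each edge by its complement, or the hypergraph by its complement. Both operations preserve $\sigma$, $\nu$, $k_*$, $m_*$ and the numbers $|d_i-d|$, and they transform $\cD$ and $\cT$ in the same way. So we assume from now on that
\[
3\le k\le n/2,\qquad 2\le m\le N/2,\qquad M:=km=nd\to\infty .
\]
Then $d/4\le\sigma^2\le d$ and $\nu=\min\{n,M\}$. Put $q=1-p$ and $\Lambda=\nu^{1/100}(1+\sigma)$.

Let $\D$ be the set of integer sequences with entries in $[0,m]$ and sum $M$ that satisfy $\max_i|d_i-d|\le\Lambda$ and $\rho\le2m/3$. Sequences with an entry outside $[0,m]$ have probability $0$ in both models. Those in $\D$ have positive probability in $\cT$, since $d+\Lambda\le pN$ and $m\le qN$.

Every non-negative sequence with sum $M$ and $\max_i|d_i-d|\le\Lambda$ satisfies
\begin{equation}\label{rhobound}
\rho=O(\nu^{1/50}).
\end{equation}
For $d\ge1$ this follows from $\rho\le\Lambda^2/\sigma^2$, and for $d<1$ from $\sum_i(d_i-d)^2\le\sum_id_i^2\le M(1+\Lambda)$.

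If $m$ sets of size $k$ have degree sequence $\dv$, then the average of $|S\setminus S'|$ over ordered pairs of them is
\begin{equation}\label{V}
V=V(\dv)=k-\sum_{i=1}^n\frac{d_i(d_i-1)}{m(m-1)}=kq\,\frac{m-(1-\mu)\rho}{m-1}.
\end{equation}
Note that $V\ge k/6$ on $\D$.

We use two standard facts, both of which can be found in~\cite{Pitman}. First, $h$ is the distribution of a sum of independent Bernoulli variables. Its mean is $d$ and its variance is $\sigma^2N/(N-1)$. Second, any such sum $X$, with mean $\lambda$ and variance $v>0$, satisfies
\[
\pr(X=j)=(2\pi v)^{-1/2}e^{-(j-\lambda)^2/(2v)}+O(1/v)
\]
uniformly in $j$. Since $n\sigma^2\to\infty$, it follows that
\begin{equation}\label{Tformula}
\pr_\cT(\dv)\sim\sqrt{2\pi n\sigma^2}\,\prod_{i=1}^nh(d_i).
\end{equation}
It also follows that conditioning on the sum multiplies the probability of any event determined by at most $\lceil n/2\rceil$ coordinates by $O(1)$.

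The set that we use for Corollary~\ref{c:model} is
\[
\W=\{\dv\in\D:\ |\rho(\dv)-1|\le\nu^{-1/100}\}.
\]

\begin{lemma}\label{l:typical}
We have $\pr_\cT(\W)=1-n^{-\omega}$. Moreover:
\begin{itemize}
\item[(a)] if $M<n^{0.1}$, then $\pr_\cD(\W)=1-n^{-\omega}$;
\item[(b)] if $M\ge n^{0.1}$, then $\pr_\cD(\D)=1-n^{-\omega}$ and $\pr_\cT(\D\setminus\W)\le\exp(-\nu^{0.9})$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $M<n^{0.1}$. Define the \emph{excess} of $\dv$ to be $M$ minus the number of its non-zero entries, and fix $j$.

Choose $m$ independent random $k$-sets, one vertex at a time. Each vertex repeats an earlier one with conditional probability at most $2M/n$. The sets are distinct with probability at least $1/2$. So in $\cD$ the excess is at least $j$ with probability at most $2(2M^2/n)^j$.

The distribution of $\cT$ is that of $M$ balls thrown into $n$ boxes, reweighted by $\prod_id_i!\,h(d_i)$. The sequence $j!\,h(j)$ is log-concave, so this weight is largest on the $0$-$1$ sequences. These have probability at least $1/2$ before reweighting, so the same bound holds in $\cT$.

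A sequence of excess less than $j$ has bounded entries and $\rho=1+O(1/M)$, and so lies in $\W$ for large $n$. As $j$ is arbitrary, $\W$ has probability $1-n^{-\omega}$ in both models.

Now suppose that $M\ge n^{0.1}$. If $X$ has distribution $h$, then Bernstein's inequality gives
\[
\pr\big(|X-d|>r(1+\sigma)\big)\le2e^{-cr}\qquad(r\ge1).
\]
Hence $\max_i|d_i-d|\le\Lambda$ with probability $1-n^{-\omega}$ in both models.

Since $\sigma^2\ge1/n$, the same bound shows that $(X-d)^2\one_{\{|X-d|\le\Lambda\}}$ has mean $\sigma^2(1+O(1/n))$. This variable takes values in $[0,\Lambda^2]$, and $n\sigma^2/\Lambda^2\ge c\nu^{0.98}$. Apply Chernoff's bound to each half of the coordinates. We find that in $\cT$, the probability that $\max_i|d_i-d|\le\Lambda$ and $|\rho-1|>\nu^{-1/100}$ is at most $C\exp(-c\nu^{0.96})$. This proves both statements about $\cT$.

It remains to check the condition $\rho\le2m/3$ in $\cD$. If $m\ge\nu^{0.1}$, it follows from~\eqref{rhobound}. Otherwise $k\ge\nu^{0.9}\ge n^{0.09}$. Then, with probability $1-n^{-\omega}$, every two edges meet in $kp+O(k^{2/3})$ vertices. In that event $V=kq+O(k^{2/3})$, and~\eqref{V} gives $(1-\mu)\rho=1+O(mk^{-1/3})$. So $\rho=1+o(1)$.
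\end{proof}

\section{Ratios and paths}\label{s:ratios}

Let $\sv$ be a sequence with sum $M$, and let $a\ne b$ be vertices. With $\ve_a$ the $a$th unit vector, we write
\[
\sv^+=\sv+\ve_a-\ve_b,\qquad\gamma=s_a-s_b+1 .
\]
Given a $k$-graph $H$, let $x$ be the number of $(k-1)$-sets $f\subseteq[n]\setminus\{a,b\}$ with $f\cup\{a\}\in H$ and $f\cup\{b\}\notin H$. Define $y$ in the same way with $a$ and $b$ exchanged. If $H$ has degree sequence $\sv$, then $x+1-y=\gamma$.

\begin{lemma}\label{l:ratio}
Suppose that $\gamma\ge0$. Then $g(\sv^+)\le g(\sv)$. If $g(\sv)>0$ and $H$ is uniformly random with degree sequence $\sv$, then
\[
\frac{g(\sv^+)}{g(\sv)}=\ex\,\frac y{x+1}=1-\gamma\,\ex\,\frac1{x+1}.
\]
\end{lemma}

\begin{proof}
Call two $k$-graphs equivalent if one is obtained from the other by exchanging $f\cup\{a\}$ and $f\cup\{b\}$ for some of the sets $f$ counted by $x+y$. Suppose that a class contains a $k$-graph with degree sequence $\sv$ and parameters $x,y$. Then it contains $\binom{x+y}x$ members with degree sequence $\sv$, and $\binom{x+y}{x+1}=\binom{x+y}x\frac y{x+1}$ members with degree sequence $\sv^+$. A $k$-graph with degree sequence $\sv^+$ has $x\ge\gamma+1\ge1$, so it belongs to such a class.
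\end{proof}

The same proof applies to $0$-$1$ matrices with given margins, when one unit is moved between the sums of two columns. In that setting $x$ and $y$ are the sizes of the two set differences between the columns.

The corresponding ratio in $\cT$ is
\begin{equation}\label{tau}
\tau:=\frac{\pr_\cT(\sv^+)}{\pr_\cT(\sv)}
=\frac{s_b}{s_a+1}\cdot\frac{m-s_a}{m-s_b+1}\cdot\frac{pN-s_a}{pN-s_b+1}\cdot\frac{qN-m+s_b}{qN-m+s_a+1}.
\end{equation}
In each of the four fractions, the denominator exceeds the numerator by $\gamma$. We also have
\begin{equation}\label{drho}
\rho(\sv^+)-\rho(\sv)=\frac{2\gamma}{n\sigma^2}.
\end{equation}

Fix a sequence $\dv^0$ with sum $M$ and all entries in $\{\lfloor d\rfloor,\lceil d\rceil\}$. An \emph{outward path} to $\dv$ starts at $\dv^0$. From a sequence $\sv\ne\dv$ it steps to $\sv^+$, for some choice of
\begin{equation}\label{AB}
a\in A=\{i:s_i<d_i\}\qquad\text{and}\qquad b\in B=\{i:s_i>d_i\}.
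\end{equation}
At each step $s_a\ge\lfloor d\rfloor$ and $s_b\le\lceil d\rceil$, so $\gamma\ge0$. Hence $\rho$ never decreases along the path, and each entry stays between its initial and final values. So if $\dv\in\D$, the whole path lies in $\D$.

Lemma~\ref{l:ratio} shows that $g(\dv)\le g(\dv^0)$ for every $\dv$. Therefore
\begin{equation}\label{mode}
\pr_\cD(\dv^0)\ge(m+1)^{-n}.
\end{equation}

\section{The general method and the sparse case}\label{s:sparse}

Define
\[
F(\dv)=\frac{\pr_\cD(\dv)}{\pr_\cT(\dv)},\qquad\varphi(\rho)=\frac{m-1}2\log\frac{m-1}{m-\rho}.
\]
Then $\varphi(1)=0$, and $\varphi'(\rho)=(m-1)/(2(m-\rho))$ lies in $[0,3/2]$ for $0\le\rho\le2m/3$. Most of our work goes into the following statement.

\begin{proposition}\label{p:key}
Uniformly for $\dv\in\D$, we have $F(\dv)>0$ and
\[
\log F(\dv)-\log F(\dv^0)=\varphi(\rho(\dv))-\varphi(\rho(\dv^0))+o(1+\rho(\dv)).
\]
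\end{proposition}

\noindent{\bf Outline of the method}
\smallskip

Step 1. Estimate $F(\sv^+)/F(\sv)$ for one step of an outward path, with an error that is small compared with the increment~\eqref{drho}. In the dense case there is a further error, which is small on average over the available steps.

Step 2. Multiply these estimates along the path to obtain Proposition~\ref{p:key}.

Step 3. Find $F(\dv^0)$ from Lemma~\ref{l:typical} and the fact that $\cD$ and $\cT$ are both probability distributions.
\medskip

We carry out the first two steps separately in three cases:
\begin{itemize}
\item the \emph{sparse case}, where $k\ge5$ and $d<k^3n^{1.3}$, or $k\le4$ and $d<n^{0.1}$;
\item the \emph{intermediate case}, where $k\le4$ and $n^{0.1}\le d<k^3n^{1.3}$;
\item the \emph{dense case}, where $d\ge k^3n^{1.3}$.
\end{itemize}

For the rest of this section we are in the sparse case. Here the hypergraph has few edges, but its incidence matrix may have density as high as $1/2$. We have
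\begin{equation}\label{sparse}
n\mu\to0\qquad\text{and}\qquad m^2(3p/2)^k\to0 .
\end{equation}
For $k\le4$, use $\mu=d/\binom{n-1}{k-1}$ and $m^2p^k=d^2p^{k-2}$. For $k\ge5$, the first limit follows from $\binom{n-1}{k-1}\ge ck^3n^4$. The second follows from $m\le k^2n^{2.3}$, on considering $k\le\log^2n$ and $k>\log^2n$ separately.

If $m>k$, then $m\to\infty$ and $\nu\le m^2$, so that $\Lambda\le m^{0.02}(1+\sqrt{pm})$. Consequently, for $\sv\in\D$ and large $n$,
\begin{equation}\label{maxdeg}
\max_i s_i/m\le\tfrac32\max\{p,m^{-0.9}\}\qquad\text{if } m>k .
\end{equation}
In particular, if $k$ is bounded then $\max_is_i=o(m)$. In that case also $V\sim k$, by~\eqref{rhobound} and~\eqref{V}.

We regard the columns $C_1,C_2,\ldots$ of a $0$-$1$ matrix as sets of rows. Suppose that the matrix is uniformly random with given margins. Condition on all columns except $C_1$ and $C_j$. This determines their symmetric difference $U$, and $C_1\cap U$ is then a uniformly random subset of $U$ of a fixed size. We refer to this as \emph{resampling} the two columns. We write $\|X\|_6=(\ex X^6)^{1/6}$, and $w(S)=\sum_{i\in S}w_i$ for a vector $w$.

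\begin{lemma}\label{l:column}
Consider a uniformly random $0$-$1$ matrix with given margins and $\ell$ columns, whose column sums lie in $\{k-2,k-1,k\}$. For any weights $w_i\in[0,1]$ on the rows,
\[
\Big\|w(C_1)-\frac1\ell\sum_{j=1}^\ell w(C_j)\Big\|_6=O(\sqrt k).
\]
\end{lemma}

\begin{proof}
Resample $C_1$ and $C_j$. We have $w(C_1)-w(C_j)=2w(C_1\cap U)-w(U)$, where $|U|\le2k$ and $|C_1\cap U|$ is within $1$ of $|U|/2$. So the conditional mean of this difference is $O(1)$. Hoeffding's inequality for sampling without replacement~\cite{Hoeffding} then gives $\|w(C_1)-w(C_j)\|_6=O(\sqrt k)$. Average over $j$ and use the triangle inequality.
\end{proof}

The average in Lemma~\ref{l:column} is determined by the row sums. This is what gives the law of large numbers for two edges.

\begin{lemma}\label{l:two}
Let $\sv\in\D$ and $V=V(\sv)$. Consider a uniformly random $0$-$1$ matrix with $m$ columns, whose sums are prescribed and lie in $\{k-2,k-1,k\}$. Suppose that its rows are indexed by all but at most two elements of $[n]$, and that row $i$ has sum $s_i$. Let $Y=|C_1\setminus C_2|$. Then
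\begin{itemize}
\item[(a)] $\|Y-V\|_6=O(\sqrt k)$;
\item[(b)] if $|C_1|=|C_2|=k-1$, then $\ex\,\dfrac1{Y+1}\sim\dfrac1V$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $w_i=\max\{s_i-1,0\}/(m-1)$. Condition on $C_2$, and apply Lemma~\ref{l:column} to the other $m-1$ columns, with the indicator of $C_2$ as weights. This gives
\[
\big\||C_1\cap C_2|-w(C_2)\big\|_6=O(\sqrt k).
\]
By~\eqref{V}, the average of $w(C_j)$ over all $m$ columns is $k-V+O(1)$, where the error accounts for the missing rows. So a second application gives $\|w(C_2)-(k-V)\|_6=O(\sqrt k)$. This proves~(a).

If $k\to\infty$, then (a) gives $\pr(|Y-V|>k^{0.8})=O(k^{-1.8})$. Part~(b) follows because $k/6\le V\le k$.

If $k$ is bounded, then all but at most $2\max_is_i=o(m)$ columns have sum $k$. Resampling $C_1$ with such a column $C_j$ shows that $\pr(i\in C_1\mid C_2)\le\pr(i\in C_j\mid C_2)$. Averaging over these $j$ gives $\pr(i\in C_1\mid C_2)\le2s_i/m=o(1)$. So $Y+1=k$ with probability $1-o(1)$, and (b) follows because $V\sim k$.
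\end{proof}

Let $G(\sv)$ be the number of $n\times m$ matrices with entries in $\{0,1\}$, row sums $\sv$ and all column sums $k$. Exactly $m!\,g(\sv)$ of them have distinct columns.

\begin{lemma}\label{l:distinct}
If $\sv\in\D$ and $G(\sv)>0$, then $m!\,g(\sv)\sim G(\sv)$.
\end{lemma}

\begin{proof}
It is enough to show that $\pr(C_1=C_2)=o(m^{-2})$ in a uniformly random such matrix. If $m\le k$, then $k\to\infty$, and Lemma~\ref{l:two}(a) gives $\pr(Y=0)=O(k^{-3})$.

Suppose that $m>k$, and condition on $C_2=S$. Let $T\subset S$ and $i\in S\setminus T$. For $j\ge3$, resample $C_1$ and $C_j$. Their symmetric difference is split into equal halves, so
\[
\pr(i\in C_1\mid T\subseteq C_1)\le\pr(i\in C_j\mid T\subseteq C_1).
\]
Averaging over all $j\ne2$ bounds the left side by $(s_i-1)/(m-1)\le s_i/m$. Adding the elements of $S$ one at a time, we obtain $\pr(C_1=C_2)\le(\max_is_i/m)^k$. This is $o(m^{-2})$ by~\eqref{sparse} and~\eqref{maxdeg}, since $k\ge3$.
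\end{proof}

We now come to the main estimate. Put $P(\sv)=G(\sv)/\prod_i\binom m{s_i}$.

\begin{lemma}\label{l:step}
Let $\sv,\sv^+\in\D$, with $\gamma\ge0$ and $G(\sv)>0$. Then
\[
\frac{P(\sv^+)}{P(\sv)}=1+(1+o(1))\frac\gamma{mV(\sv)} .
\]
\end{lemma}

\begin{proof}
If $\gamma=0$, then $\sv^+$ is a permutation of $\sv$. So assume that $\gamma\ge1$.

Suppose that rows $a$ and $b$ have been filled in, with $s_a+s_b$ ones in total and with $j$ columns containing a one in both rows. The remaining rows must supply $j$ columns with sum $k-2$, and $s_a+s_b-2j$ columns with sum $k-1$, and the rest with sum $k$. Let $G_j$ be the number of ways to do this, for $\max\{0,s_a+s_b-m\}\le j\le s_b$.

Passing from $j$ to $j+1$ changes two column sums from $(k-1,k-1)$ to $(k,k-2)$. The matrix form of Lemma~\ref{l:ratio} gives $G_{j+1}\le G_j$. Together with Lemma~\ref{l:two}(b), it also gives
\begin{equation}\label{dual}
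\frac{G_{j+1}}{G_j}=1-\ex\,\frac1{Y+1}=1-\frac{1+o(1)}V
\end{equation}
whenever $G_j>0$. The right side is positive, because either $V\to\infty$ or $V\sim k\ge3$. Some $G_j$ is positive, as $G(\sv)>0$. Hence they all are.

Let $I$ and $J$ be independent uniformly random subsets of $[m]$, of sizes $\alpha=s_a$ and $\beta=s_b-1$. Put $j=|I\cap J|$, and let $W=m-\alpha-\beta+j$ be the number of elements in neither set.

Adding a random new element to $J$ gives independent uniform rows with sums $(s_a,s_b)$. It increases $j$ with probability $(\alpha-j)/(m-\beta)$. Adding a random new element to $I$ instead gives rows with sums $(s_a+1,s_b-1)$, and increases $j$ with probability $(\beta-j)/(m-\alpha)$. The first probability exceeds the second by
\[
\frac{\gamma W}{(m-\alpha)(m-\beta)}.
\]
When $W=0$, both probabilities equal $1$ and $G_j$ has not been defined. For that value of $j$ we set $G_j=G_{j+1}$.

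Let $E$ and $E^+$ be the expected numbers of completions after the first and the second operation respectively. Then $P(\sv^+)/P(\sv)=E^+/E$, and by~\eqref{dual},
\[
E^+-E=\frac{\gamma\,\ex\big(W(G_j-G_{j+1})\big)}{(m-\alpha)(m-\beta)}
\sim\frac{\gamma\,\ex(WG_j)}{V(m-\alpha)(m-\beta)} .
\]
As $\ex W=(m-\alpha)(m-\beta)/m$, it remains to show that
\begin{equation}\label{decouple}
E\sim\ex G_j\qquad\text{and}\qquad\ex(WG_j)\sim\ex W\,\ex G_j .
\end{equation}

If $k$ is bounded, then $\alpha,\beta=o(m)$. So $W\sim m$ always, and $j$ increases with conditional probability $o(1)$. This gives~\eqref{decouple}.

If $k\to\infty$, then $G_{j+1}\sim G_j$ uniformly in $j$, which gives the first relation. For the second, symmetry gives $\ex(WG_j)=\ex W\,\ex(G_j\mid1\notin I\cup J)$. We can realise this conditioning by replacing the element $1$, in each of $I$ and $J$ that contains it, by a random element outside that set. This changes $j$ by at most $2$, and~\eqref{decouple} follows.
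\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key} in the sparse case]
Take any outward path to $\dv$. By~\eqref{mode} and Lemma~\ref{l:step}, $G$ is positive all along it.

We have $\gamma/(mV)=o(1)$, since $\gamma\le m$, and either $V\to\infty$ or $\gamma=o(m)$. Also $n\sigma^2=mkq(1-\mu)$ and $\mu\to0$. So Lemma~\ref{l:step}, \eqref{V} and~\eqref{drho} give
\[
\log\frac{P(\sv^+)}{P(\sv)}=(1+o(1))\,\varphi'(\rho(\sv))\frac{2\gamma}{n\sigma^2}
=(1+o(1))\big(\varphi(\rho(\sv^+))-\varphi(\rho(\sv))\big).
\]

The first two fractions in~\eqref{tau} form the ratio of the values of $\prod_i\binom m{s_i}$ at $\sv^+$ and $\sv$. The logarithm of the product of the other two is $O(\gamma/(pN))$. This is $o(\gamma/(n\sigma^2))$, because $n\sigma^2/(pN)\le n\mu\to0$.

Summing along the path, the errors total $o(\rho(\dv))$. Finally, Lemma~\ref{l:distinct} replaces $G$ by $m!\,g$ at the two ends, at a cost of $o(1)$.
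\end{proof}

\section{The intermediate case}\label{s:middle}

Here $k\in\{3,4\}$ and $n^{0.1}\le d<64n^{1.3}$. So $\mu=O(d/n^2)=O(n^{-0.7})$ and $\Lambda=O(n^{0.01}\sqrt d)$. Put
\[
\lambda=\mu+1/n,\qquad\delta=\lambda+\Lambda/d .
\]
These bounds imply that
\begin{equation}\label{small}
\delta=o(1),\qquad\lambda\delta=o(1/n),\qquad d\lambda^4=o(1/n).
\end{equation}
Let $\sv\in\D$ with $g(\sv)>0$, and let $H$ be uniformly random with degree sequence $\sv$.

\begin{lemma}\label{l:edges}
If $Q$ is a family of $O(1)$ distinct $k$-sets, then $\pr(Q\subseteq H)=\mu^{|Q|}(1+O(\delta))$.
\end{lemma}

\begin{proof}
Suppose that $\pr(Q\subseteq H)>0$, and let $S\notin Q$ be a $k$-set. Among the $k$-graphs with degree sequence $\sv$ that contain $Q$, let $\cH_1$ be those containing $S$, and let $\cH_0$ be the others. By induction, it is enough to prove that $|\cH_1|/|\cH_0|=\mu(1+O(\delta))$.

A switching is given by a $k\times k$ array of distinct vertices whose first row is $S$ in increasing order, and in which no row or column belongs to $Q$. It applies to a member of $\cH_1$ that contains all the rows and none of the columns. It replaces the rows by the columns, producing a member of $\cH_0$.

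Given a member of $\cH_1$, there are $(k!\,m)^{k-1}$ ways to choose ordered edges for the other rows. For a random choice, the probability that two rows meet or that a row is in $Q$ is $O(1/n)$. The entries of a column below the first row are independent, with point probabilities $O(1/n)$. So a column is an edge with probability $O(d/n^{k-1})=O(\mu)$. Hence $(k!\,m)^{k-1}(1-O(\lambda))$ switchings apply.

Given a member of $\cH_0$, there are $((k-1)!\,d)^k(1+O(\delta))$ ways to choose edges as columns, each ordered so as to begin with the appropriate vertex of $S$. Therefore
\begin{equation}\label{upper}
\frac{|\cH_1|}{|\cH_0|}\le\frac{((k-1)!\,d)^k}{(k!\,m)^{k-1}}(1+O(\delta))=\mu(1+O(\delta)).
\end{equation}
Applying~\eqref{upper} repeatedly shows that, given $Q\subseteq H$, any $r=O(1)$ further $k$-sets are all edges with probability $O(\mu^r)$. The same is then true for a random member of $\cH_0$.

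We use this to bound the expected number of choices of columns that do not reverse a switching.
\begin{itemize}
\item There are $O(d^{k-1})$ choices with a column in $Q$ or with two equal columns.
\item There are $O(n^{2k-3})$ intersecting pairs of $k$-sets through two given vertices of $S$. So the remaining choices in which two columns meet contribute $O(n^{2k-3}\mu^2d^{k-2})=O(d^k/n)$.
\item In all other failures the array has distinct entries and one of its rows is an edge. These contribute $O(n^{k(k-1)}\mu^{k+1}+n^{k(k-2)}\mu^k)=O(d^k\lambda)$, where the second term accounts for rows in $Q$.
\end{itemize}
The total is $O(d^k\delta)$. So the lower bound matching~\eqref{upper} holds as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key} in the intermediate case]
Consider a step from $\sv$ to $\sv^+$ on an outward path, where $g(\sv)>0$. Let $z=s_a-x$. Then $z$ counts the edges containing both $a$ and $b$, together with the sets $f$ for which $f\cup\{a\}$ and $f\cup\{b\}$ are both edges.

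The events counted by $z$ involve disjoint families of $k$-sets. So Lemma~\ref{l:edges} gives $\ex\binom zr=O((d\lambda)^r)$ for fixed $r$, and
\[
\ex z=\bigg(\binom{n-2}{k-2}\mu+\binom{n-2}{k-1}\mu^2\bigg)(1+O(\delta))
=d\Big(\frac{k-1}n+\mu+O(\lambda\delta)\Big).
\]
In particular, $\ex z^2=O(d^2\lambda\delta)$ and $\pr(z>d/2)=O(\lambda^4)$.

When $z\le d/2$ we have $1/(x+1)=(1+O(\delta+z/d))/d$, and we always have $z/(x+1)\le2d$. Using~\eqref{small}, we obtain
\[
\ex\,\frac z{x+1}=\frac{k-1}n+\mu+o(1/n).
\]
Since $y=s_b-z$, Lemma~\ref{l:ratio} now gives
\[
\frac{g(\sv^+)}{g(\sv)}=\frac{s_b}{s_a+1}\Big(1-\frac\gamma{s_b}\,\ex\,\frac z{x+1}\Big)
=\frac{s_b}{s_a+1}\exp\Big(-\frac\gamma d\Big(\frac{k-1}n+\mu+o(1/n)\Big)\Big).
\]
In particular, $g(\sv^+)>0$.

We have $1/m=p/d$ and $1/(pN)=\mu/d$. So~\eqref{tau} gives
\[
\tau=\frac{s_b}{s_a+1}\exp\Big(-\frac\gamma d\Big(\frac kn+\mu+O(\lambda^2)\Big)\Big).
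\]
Dividing, and using $\sigma^2\sim d$, we find that
\[
\log\frac{F(\sv^+)}{F(\sv)}=(1+o(1))\frac\gamma{n\sigma^2}.
\]
By~\eqref{drho}, the sum along the path is $(\frac12+o(1))(\rho(\dv)-\rho(\dv^0))$. This is the required estimate, because $\rho=o(m)$ by~\eqref{rhobound}, and so $\varphi'\sim1/2$.
\end{proof}

\section{The dense case}\label{s:dense}

Now $d\ge k^3n^{1.3}$ and $\Lambda=\Theta(n^{0.01}\sqrt d)$. For a $k$-graph $H$, put $\xi_S=\one_{\{S\in H\}}-\mu$. Define a symmetric $n\times n$ matrix $\Gamma$, with zero diagonal, by
\[
\Gamma_{ab}=(1-2\mu)\sum_{S\supseteq\{a,b\}}\xi_S+\sum_f\xi_{f\cup\{a\}}\xi_{f\cup\{b\}}\qquad(a\ne b),
\]
where $f$ ranges over the $(k-1)$-subsets of $[n]\setminus\{a,b\}$.

Suppose that $H$ has degree sequence $\sv$, and put $u=(s_a+s_b)/2-d$. The contribution of a set $f$ to $(x+y)/2$ is
\[
\mu(1-\mu)+\tfrac12(1-2\mu)\big(\xi_{f\cup\{a\}}+\xi_{f\cup\{b\}}\big)-\xi_{f\cup\{a\}}\xi_{f\cup\{b\}}.
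\]
There are $\binom{n-2}{k-1}=Npq\,n/(n-1)$ such sets, and $\sum_{S\ni a}\xi_S=s_a-d$. Hence
\begin{equation}\label{xy}
\frac{x+y}2=\sigma^2+\frac{\sigma^2}{n-1}+(1-2\mu)u-\Gamma_{ab}.
\end{equation}
The term $\sigma^2/(n-1)$ is the source of the factor $e^{\rho/2}$. Single entries of $\Gamma$ may be larger than this term, so we control them through the operator norm. Let $\cE$ be the event that $\|\Gamma\|\le dn^{-0.1}$, and put $\theta=\exp(-kn^{1.05})$.

\begin{lemma}\label{l:norm}
If $\pr_\cD(\sv)\ge\theta$, then a uniformly random $k$-graph with degree sequence $\sv$ satisfies $\cE$ with probability at least $1-\theta$.
\end{lemma}

\begin{proof}
First let every $k$-set be an edge independently with probability $\mu$. Put $\eta=n^{-0.1}$ and fix a unit vector $v$. Then
\[
v^{\mathsf T}\Gamma v=(1-2\mu)\sum_S\alpha_S\xi_S+\sum_fQ_f,
\]
where $f$ now ranges over all $(k-1)$-sets and
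\[
\alpha_S=\sum_{\substack{a,b\in S\\a\ne b}}v_av_b,\qquad
Q_f=\sum_{\substack{a,b\notin f\\a\ne b}}v_av_b\,\xi_{f\cup\{a\}}\xi_{f\cup\{b\}}.
\]

We have $|\alpha_S|\le k\sum_{a\in S}v_a^2\le k$, and so $\mu\sum_S\alpha_S^2\le k^2d$. By Bernstein's inequality, $|\sum_S\alpha_S\xi_S|$ exceeds $\eta d/4$ with probability at most $2\exp(-c\eta^2d/k^2)$.

Next, $\ex Q_f=0$ and $\ex Q_f^2\le2\mu^2$. Also $|Q_f|\le1+L^2$, where $L=\sum_{a\notin f}v_a\xi_{f\cup\{a\}}$. Hoeffding's inequality gives $\pr(|L|>r)\le2e^{-2r^2}$, so $\ex(Q_f^2e^{|Q_f|})=O(1)$. For $|t|\le1/2$, the Cauchy--Schwarz inequality now gives
\[
\ex e^{tQ_f}\le1+t^2\,\ex\big(Q_f^2e^{|Q_f|/2}\big)\le\exp(Ct^2\mu).
\]

We use Finner's inequality~\cite{Finner}: if $Z_f\ge0$ are functions of independent variables, and each variable affects at most $k$ of them, then $\ex\prod_fZ_f^{1/k}\le\prod_f(\ex Z_f)^{1/k}$. Each $\xi_S$ affects $k$ of the $Q_f$, and the number of sets $f$ is $\binom n{k-1}\le2d/\mu$. Therefore
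\[
\ex\exp\Big(\frac tk\sum_fQ_f\Big)\le\exp(2Ct^2d/k).
\]
Taking $t$ to be a small positive or negative multiple of $\eta$ shows that $|\sum_fQ_f|$ exceeds $\eta d/4$ with probability at most $2\exp(-c\eta^2d/k)$.

The unit sphere has a $\frac14$-net of at most $9^n$ points, and $\|\Gamma\|$ is at most twice the maximum of $|v^{\mathsf T}\Gamma v|$ over such a net. So $\cE$ fails with probability at most
\[
4\cdot9^n\exp(-c\eta^2d/k^2)\le4\cdot9^n\exp(-ckn^{1.1}).
\]

The most likely number of edges is $m$. So the degree sequence equals $\sv$ with probability at least $\theta/(N+1)$, where $N\le n^k$. Conditioning on this event gives the uniform distribution, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:densestep}
Let $\sv,\sv^+\in\D$, with $\gamma\ge0$ and $\pr_\cD(\sv)\ge\theta$. Then
\[
\log\frac{F(\sv^+)}{F(\sv)}=(1+o(1))\frac\gamma{n\sigma^2}+\varepsilon_{ab},
\]
where
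\begin{equation}\label{eps}
\varepsilon_{ab}=-\frac\gamma{\sigma^4}\,\ex(\Gamma_{ab}\one_\cE)+O\Big(\frac\Lambda{d^3}\,\ex(\Gamma_{ab}^2\one_\cE)+\theta\Big).
\end{equation}
The expectations refer to a uniformly random $k$-graph with degree sequence $\sv$.
\end{lemma}

\begin{proof}
Note that $\gamma,u=O(\Lambda)=o(d)$. For $z\ge d/8$ we have
\begin{equation}\label{mid}
\log\frac{z-\gamma/2}{z+\gamma/2}=-\frac\gamma z+O\Big(\frac{\gamma\Lambda^2}{d^3}\Big).
\end{equation}
The four fractions in~\eqref{tau} have this form, with $z-\frac12$ equal to
\[
p\mu N+u,\qquad q\mu N-u,\qquad p(1-\mu)N-u,\qquad q(1-\mu)N+u .
\]
At $u=0$ these numbers are all at least $d$. The sum of their reciprocals there is $1/\sigma^2$, and its derivative with respect to $u$ is $-(1-2p)(1-2\mu)/\sigma^4$. Since $p\Lambda$ and $\Lambda^2/d$ are both $o(d/n)$, we obtain
\[
\log\tau=-\frac\gamma{\sigma^4}\big(\sigma^2-(1-2\mu)u+o(d/n)\big).
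\]

The fraction $y/(x+1)$ has the same form, with $z=(x+y+1)/2$. On $\cE$ we have $z\sim\sigma^2$ by~\eqref{xy}. Expanding $1/z$ in~\eqref{mid} gives
\[
\log\frac y{x+1}=-\frac\gamma{\sigma^4}\Big(\sigma^2-\frac{\sigma^2}n-(1-2\mu)u+\Gamma_{ab}+O(\Gamma_{ab}^2/d)+o(d/n)\Big).
\]
Thus, uniformly on $\cE$,
\[
\frac1\tau\cdot\frac y{x+1}=\exp\Big((1+o(1))\frac\gamma{n\sigma^2}\Big)
\Big(1-\frac{\gamma\Gamma_{ab}}{\sigma^4}+O\Big(\frac{\Lambda\Gamma_{ab}^2}{d^3}\Big)\Big),
\]
and the last factor is $1+o(1)$.

Outside $\cE$, the left side is $O(1)$. By Lemma~\ref{l:ratio}, its expectation is $F(\sv^+)/F(\sv)$. Take expectations using Lemma~\ref{l:norm}, and then take logarithms. The quadratic term of the logarithm is absorbed in the error in~\eqref{eps}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key} in the dense case]
Suppose that an outward path to $\dv$ has reached $\sv$, with $r\ge1$ steps remaining, and that $\pr_\cD(\sv)\ge\theta$. Each entry of $\sv$ is within $\Lambda+1$ of its final value. So $r\le n(\Lambda+1)$, and the sets $A$ and $B$ in~\eqref{AB} both have size at least $\max\{1,r/(\Lambda+1)\}$.

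We have $\gamma=(s_a-d+1)-(s_b-d)$, which is a function of $a$ minus a function of $b$. It follows that
\[
\Big|\sum_{a\in A,\,b\in B}\gamma\,\Gamma_{ab}\Big|\le(2\Lambda+1)\|\Gamma\|\sqrt{|A||B|},
\qquad
\sum_{a\in A,\,b\in B}\Gamma_{ab}^2\le|A|\,\|\Gamma\|^2 .
\]
The expectations in~\eqref{eps} refer to the same distribution for all $a$ and $b$. So the average of $\varepsilon_{ab}$ over $A\times B$ has absolute value at most
\[
\eta_r=C\Big(\frac\Lambda{dn^{0.1}}\min\Big\{1,\frac\Lambda r\Big\}+\theta\Big).
\]
Since $\Lambda^2/d=O(n^{0.02})$ and $\Lambda\le n^k$, we have
\begin{equation}\label{sumeta}
\sum_{r\le n(\Lambda+1)}\eta_r=O(n^{-0.08}\log n+n\Lambda\theta)=o(1).
\end{equation}

For the lower bound, choose at each step a pair with $\varepsilon_{ab}\ge-\eta_r$. We check by induction that the hypothesis $\pr_\cD(\sv)\ge\theta$ holds all along this path. If it held at all earlier steps, then Lemma~\ref{l:densestep} and~\eqref{sumeta} give $F(\sv)\ge F(\dv^0)/2$. Each step has $\log\tau=O(\gamma/d)$, so by~\eqref{drho} and~\eqref{rhobound},
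\[
\pr_\cT(\sv)/\pr_\cT(\dv^0)\ge\exp(-O(n^{1.02})).
\]
With~\eqref{mode}, this gives
\[
\pr_\cD(\sv)\ge\exp\big(-O(kn\log n+n^{1.02})\big)\ge\theta,
\]
as required. Summing along the path, we obtain
\[
\log F(\dv)-\log F(\dv^0)\ge\big(\tfrac12+o(1)\big)\big(\rho(\dv)-\rho(\dv^0)\big)-o(1).
\]

We have also shown that $\pr_\cD(\dv)\ge\theta$ for every $\dv\in\D$. So Lemma~\ref{l:densestep} applies along every outward path in $\D$. Choosing instead a pair with $\varepsilon_{ab}\le\eta_r$ at each step gives the matching upper bound. As before $\varphi'\sim1/2$, and the proposition follows.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:model}]
By Proposition~\ref{p:key}, there is a number $K=K(n,k,m)>0$ such that
\[
\pr_\cD(\dv)=K\,\pr_\cT(\dv)\exp\big(\varphi(\rho)+o(1+\rho)\big)
\]
uniformly on $\D$. On $\W$ the exponential factor is $1+o(1)$. Since $\pr_\cT(\W)\to1$, this gives $\pr_\cD(\W)\sim K$. In particular, $K\le2$ for large $n$.

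We claim that $\pr_\cD(\W)=1-n^{-\omega}$. If $M<n^{0.1}$, this is Lemma~\ref{l:typical}(a). Otherwise, Lemma~\ref{l:typical}(b) and~\eqref{rhobound} give $\pr_\cD(\D)=1-n^{-\omega}$ and
\[
\pr_\cD(\D\setminus\W)\le2\exp\big(O(\nu^{1/50})-\nu^{0.9}\big)=n^{-\omega}.
\]
This proves the claim.

It follows that $K\to1$, which proves Theorem~\ref{t:main}. It also follows that $\W$ has the properties required in Corollary~\ref{c:model} when $m_*\ge2$. When $m_*\le1$, the two models are identical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:regular}]
After the reductions in Section~\ref{s:prelim}, the common degree is still a positive integer. So $k_*m_*\ge n$, and hence $m_*\ge2$. Apply Theorem~\ref{t:main} with $\rho=0$, substitute~\eqref{Tformula}, and multiply by $\binom Nm$.
\end{proof}

\section{Concluding remarks}\label{s:final}

The hypothesis $k_*m_*\to\infty$ cannot be dropped from Corollary~\ref{c:model}. For $k=3$ and $m=2$, the event that exactly one vertex has degree $2$ has probability asymptotic to $9/n$ in $\cD$, and to $15/(2n)$ in $\cT$.

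The restriction $k\ge3$ in Theorem~\ref{t:main} is also necessary. For regular graphs, the formula in~\cite{LW} differs from the expression in Theorem~\ref{t:regular} by a factor asymptotic to $e^{-1/4}$. We have not treated the graph case here.

Two things are left open. We have not made the rate of convergence explicit. Also, the relative error in Theorem~\ref{t:main} is shown to be $o(1)$ only when $\rho$ is bounded. A formula with relative error $o(1)$ for substantially irregular sequences, valid for all $k$ and $m$, would need a sharper form of Lemma~\ref{l:two}(b).

\end{document}
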